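\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dx}{\,\mathrm{d}x}

\title{Computing the first eigenvalue of the $p$-Laplacian on convex domains in time polynomial in the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the first Dirichlet eigenvalue of the $p$-Laplacian on a convex body in $\R^d$ can be computed to any fixed relative accuracy by a randomized algorithm whose cost is polynomial in $d$, with an absolute exponent. This holds for every $1\le p<\infty$ and includes the Cheeger constant. The algorithm rests on a structure theorem: up to a small error, the eigenvalue is that of a nonlinear problem in boundedly many variables, in which all the other variables enter through a single eigenvalue of the Laplacian. We also characterize the convex bodies for which Cheeger's inequality is asymptotically sharp, and show that the cost is exponential in $d$ if either randomization or convexity is given up. Our bound is not polynomial in the accuracy.
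\end{abstract}

\noindent\textbf{AMS subject classifications.} 65N25, 65Y20, 65C05, 35P30, 52A23

\section{Introduction}
Let $K\subset\R^d$ be a convex body, that is, a compact convex set with nonempty interior $\Omega$. The dimension $d$ is arbitrary. For $1<p<\infty$ we study the eigenvalue problem
\begin{equation}\label{pde}
-\mathrm{div}(|\nabla u|^{p-2}\nabla u)=\lambda|u|^{p-2}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
Its least eigenvalue is the best constant in the Poincar\'e inequality,
\begin{equation}\label{ray}
\lambda(p,K)=\inf_{v\in W_0^{1,p}(\Omega)\setminus\{0\}}\int_\Omega|\nabla v|^p\dx\Big/\int_\Omega|v|^p\dx .
\end{equation}
For $p=1$ this infimum is the Cheeger constant, the least ratio of perimeter to volume among subsets of $K$ \cite{KF}. We work with the normalized quantity
\[
\Lambda_p(K):=p\,\lambda(p,K)^{1/p},\qquad 1\le p<\infty .
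\]

In dimensions two and three, \eqref{ray} can be approximated by adaptive finite elements. Convergence was proved in \cite{LLMXZ} for conforming elements, and by Li, Wang and Xu \cite{LWX} for Crouzeix--Raviart elements, which also give lower bounds. These theorems do not bound the work needed for a prescribed accuracy, and the cost of meshing a domain grows exponentially with $d$. For $p=2$ one can avoid meshes by using the heat semigroup or quantum simulation. Both rely on linearity, so neither applies directly to \eqref{pde}.

In this work we show that the nonlinear problem is nevertheless free of the curse of dimensionality on convex domains. Suppose that $K$ is given by a membership test and lies between the balls of radii $1$ and $D\ge2$ about the origin. Then Algorithm \ref{alg} computes $\lambda(p,K)$ with relative error $\eps$, with probability at least $3/4$, in
\[
\Gamma_p(\eps)\,(d\log D)^{c}
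\]
operations, where $c$ is an absolute constant (Theorem \ref{thm:main}). The factor $\Gamma_p(\eps)$ that we obtain is a tower of exponentials. The result is therefore a complexity theorem, and it does not compete with finite elements in low dimension.

The analysis has two parts. First, if the inradius of $K$ is much larger than $1/\Lambda_2(K)$, then $\Lambda_p(K)$ is almost independent of $p$, and this condition is also necessary (Theorem \ref{thm:lin}). Second, a general convex body is thin in only boundedly many directions (Lemma \ref{lem:thin}), and these can be separated from the others (Proposition \ref{prop:dec} and Theorem \ref{thm:struct}). The outcome is that $K$ contains an orthogonal product $L\times A$, with $\dim L$ bounded in terms of $p$ and $\eps$, for which
\begin{equation}\label{reduced}
\inf_{u\in W_0^{1,p}(L)\setminus\{0\}}\frac{\int_L\big(p^2|\nabla u|^2+\Lambda_2(A)^2u^2\big)^{p/2}}{\int_L|u|^p}
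\end{equation}
equals $\Lambda_p(K)^p$ up to a relative error $\eps$ (Corollary \ref{cor:prod}). The algorithm finds the thin directions by sampling, uses finite elements in those directions only, and computes $\Lambda_2(A)$ by Monte Carlo integration.

We now turn to earlier work. For $p=2$, Lee \cite{Lee} gave a polynomial-time quantum algorithm on convex polytopes; see \cite{PP} for convex potentials. Neural network methods have been applied to high-dimensional eigenvalue problems \cite{HLZ} and to \eqref{pde} \cite{FS}. We know of no earlier algorithm with a proved subexponential cost for any $p\neq2$. On the analytic side, $\Lambda_p$ is nondecreasing in $p$ \cite{Lin}, which contains Cheeger's inequality $\Lambda_1\le\Lambda_2$. Sharp dimension-free reverse inequalities for convex sets are due to Brasco \cite{Bra} and Della Pietra \cite{DP}. Thus $\Lambda_2$ determines $\Lambda_p$ up to a constant factor, but no better. Cheeger's inequality and its $p$-versions become sharp along suitable sequences of sets as $d\to\infty$ \cite{Ft,BBP}, and Ercan \cite[Section 21]{Er} studies asymptotic equality, in particular on large products.

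Several of our tools are borrowed. Sampling and integration of log-concave functions come from \cite{DFK,LV06,LV07}. The Brascamp--Lieb inequality is applied to functions of the gradient of the potential, as in Klartag \cite{Kl}. The covariance of a Gaussian restricted to a convex body was used by Bobkov \cite{Bo}. Colbrook and Stepaniants \cite{CS} combine it with Fisher information and convolution to bound Laplace eigenvalues. The choice of scales in Theorem \ref{thm:struct} follows the pattern of strong regularity lemmas \cite{Tao}.

Section \ref{sec:score} gives a probabilistic form of \eqref{ray} and treats bodies with large inradius. Section \ref{sec:red} proves the structure theorem, and Section \ref{sec:alg} presents the algorithm and its analysis. Section \ref{sec:low} contains the lower bounds and Section \ref{sec:con} some open questions. The linear solver is in the appendix.

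We write $r(K)$ for the inradius and $B$ for the closed unit ball. For a subspace $F$, we write $B_F$ for its unit ball and $P_F$ for the orthogonal projection onto it. The relation $A\prec A'$ means that $A'$ contains a translate of $A$. For convex $K$,
\begin{equation}\label{add}
A\prec aK\ \text{ and }\ A'\prec a'K\quad\Longrightarrow\quad A+A'\prec(a+a')K .
\end{equation}
For a convex body of a subspace, $\Lambda_p$ is taken within that subspace. In the space $\{0\}$, functions are constants, the measure is the unit mass, and $\Lambda_p(\{0\})=0$. The symbol $\|\cdot\|_p$ is the $L^p$ norm of a function or of a random vector. Constants $C$ may change from line to line and depend only on $p$, never on the dimension or the body.

\section{Scores and Gaussian smoothing}\label{sec:score}
Let $X$ be a random vector with density $\varrho\in W^{1,1}$. Its \emph{score} is $S:=-(\nabla\varrho/\varrho)(X)$. Integration by parts gives
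\begin{equation}\label{ibp}
\E\,\mathrm{div}\,\psi(X)=\E[\psi(X)\cdot S]
\end{equation}
for bounded smooth fields $\psi$ with bounded derivative. We have $S\in L^p$ exactly when $v:=\varrho^{1/p}\in W^{1,p}$, and then $\|S\|_p=p\|\nabla v\|_p$. A function in $W^{1,p}(\R^d)$ that vanishes outside a convex body belongs to $W^{1,p}_0$ of its interior. Hence
\begin{equation}\label{score}
\Lambda_p(K)=\inf\{\|S\|_p:\ X\in K\ \text{almost surely}\}.
\end{equation}
This shows that $\Lambda_p$ is nondecreasing in $p$.

The infimum in \eqref{score} may be restricted to log-concave densities. For $p>1$, the positive first eigenfunction of a smooth bounded convex domain is log-concave \cite{Sak}, and $K$ can be approximated from inside by such domains. For $p=1$, use $\|S\|_1\le\|S\|_q$ and $\Lambda_q\to\Lambda_1$ as $q\downarrow1$; the latter follows by testing with a fixed smooth function.

For $v\in W^{1,p}\setminus\{0\}$ on a Euclidean space and $s\ge0$, define
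\[
\Phi(v,s):=\big\|(p^2|\nabla v|^2+s^2v^2)^{1/2}\big\|_p\big/\|v\|_p .
\]
If $X$ has density proportional to $|v|^p$, then $\Phi(v,s)=\|(|S|^2+s^2)^{1/2}\|_p$. The function $\Phi(v,\cdot)$ is nondecreasing and $1$-Lipschitz, and $\Phi(v,as)\le a\,\Phi(v,s)$ for $a\ge1$.

\begin{lemma}\label{lem:inr}
Let $X\in K$ have score $S$, and let $r=r(K)$. Then
\[
r\|S\|_1\ge1\qquad\text{and}\qquad \E(|S|-2)_+\ge2e^{-4r}.
\]
In particular $r(K)\Lambda_1(K)\ge1$.
\end{lemma}
\begin{proof}
The function $\xi=\dist(\cdot,\partial K)$ is concave on $K$, with $|\nabla\xi|=1$ almost everywhere. Thus $\int\nabla\xi\cdot\nabla\phi\ge0$ for all nonnegative $\phi\in W_0^{1,1}(\Omega)$. Taking $\phi=\varrho\,g(\xi)$ with $0\le g\in C^1[0,r]$ gives
\[
\E\big[|S|\,g(\xi(X))\big]\ge-\E g'(\xi(X)).
\]
The choice $g(\tau)=r-\tau$ gives the first claim. The choice $g(\tau)=e^{-4\tau}$ gives $\E[(|S|-2)e^{-4\xi(X)}]\ge2\E e^{-4\xi(X)}$, and hence the second.
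\end{proof}

\begin{lemma}\label{lem:cut}
Let $A$ be a compact convex set, and suppose that $\int_{A^c}|v|^p\le\beta\int|v|^p$ with $\beta<1$. For $\tau>0$ put $\chi=(1-\dist(\cdot,A)/\tau)_+$. Then $\chi v$ vanishes outside $A+\tau B$, and
\[
(1-\beta)\,\Phi(\chi v,s)\le\Phi(v,s)+p\beta^{1/p}/\tau .
\]
\end{lemma}
\begin{proof}
We have $\|\chi v\|_p\ge(1-\beta)\|v\|_p$ and $(p\nabla(\chi v),s\chi v)=\chi\,(p\nabla v,sv)+(pv\nabla\chi,0)$. Moreover $|\nabla\chi|\le1/\tau$, and $\nabla\chi=0$ almost everywhere on $A$. Apply the triangle inequality.
\end{proof}

The next lemma is the reason why the nonlinearity can disappear. Gaussian noise makes the length of the score almost constant. Although the noise has length of order $\sqrt{td}$, its effect on the mean of a Lipschitz function is bounded independently of $d$.

\begin{lemma}\label{lem:smooth}
Let $X$ be a bounded random vector with a log-concave density and score $S$. Let $G$ be an independent standard Gaussian vector in a subspace $F$. For $t>0$, the vector $X_t:=X+\sqrt t\,G$ has score $S_t=\E[S\,|\,X_t]$, and the following hold.
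\begin{itemize}
\item[(i)] For $1\le m<\infty$, we have $\big\|\,|P_FS_t|-\E|P_FS_t|\,\big\|_m\le C_mt^{-1/2}$, where $C_m$ depends only on $m$.
\item[(ii)] If $\phi$ is Lipschitz and $|P_F\nabla\phi|\le\ell$, then $\E\phi(X_t)\le\E\phi(X)+\frac12t\ell\|S\|_1$.
\end{itemize}
\end{lemma}
\begin{proof}
The formula for $S_t$ follows by differentiating the convolution.

(i) Let $X'=X_t+\sqrt\tau\,G'$, where $G'$ is an independent standard Gaussian vector in $F^\perp$. By Pr\'ekopa's theorem, $X'$ has density $e^{-V}$ with $V$ smooth and convex. With $\Theta=tP_F+\tau P_{F^\perp}$, differentiation gives
\[
H:=D^2V=\Theta^{-1}-\Theta^{-1}\operatorname{Cov}(X\,|\,X'=\cdot\,)\,\Theta^{-1}\le\Theta^{-1}.
\]
The Brascamp--Lieb inequality \cite{BL} states that $\operatorname{Var}f(X')\le\E[\nabla f\cdot H^{-1}\nabla f]$. We apply it to $f=g(P_F\nabla V)$, where $g\in C^1(F)$ is bounded with bounded gradient. Then $\nabla f=H\nabla g$ with $\nabla g\in F$. For $b:=P_F\nabla V(X')$ we obtain
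\[
\operatorname{Var}g(b)\le\E[\nabla g(b)\cdot H\nabla g(b)]\le t^{-1}\E|\nabla g(b)|^2 .
\]
(If $H$ is singular, use the potential $V+\eta|x|^2/2$ with the same $f$, note that $H(H+\eta)^{-1}H\le H$, and let $\eta\to0$.)

So the law of $b$ satisfies a Poincar\'e inequality with constant $1/t$. By the Gromov--Milman theorem \cite{GM}, $1$-Lipschitz functions of $b$ have exponential tails at the scale $t^{-1/2}$. In particular $\||b|-\E|b|\|_m\le C_mt^{-1/2}$. Finally, $b=\E[P_FS_t\,|\,X']$ tends to $P_FS_t$ in $L^1$ as $\tau\to0$, because $P_FS_t$ is an $L^1$ limit of bounded continuous functions of $X_t$. Fatou's lemma gives (i).

(ii) After mollification, $\phi$ has bounded second derivatives. The heat equation and \eqref{ibp} then give
\[
\tfrac{\mathrm d}{\mathrm dt}\E\phi(X_t)=\tfrac12\E\,\mathrm{div}(P_F\nabla\phi)(X_t)=\tfrac12\E[P_F\nabla\phi(X_t)\cdot S_t]\le\tfrac12\ell\|S\|_1 .\qedhere
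\]
\end{proof}

\begin{theorem}\label{thm:lin}
For every $1\le p<\infty$ and every convex body $K$,
\begin{equation}\label{lin}
\Lambda_1(K)\le\Lambda_p(K)\le\Big(1+C\big(r(K)\Lambda_1(K)\big)^{-1/4}\Big)\Lambda_1(K)\le C\Lambda_1(K).
\end{equation}
If $1\le p<q<\infty$ and $K_n$ are convex bodies of arbitrary dimensions, then
\[
\Lambda_p(K_n)/\Lambda_q(K_n)\to1\quad\Longleftrightarrow\quad r(K_n)^2\lambda(2,K_n)\to\infty .
\]
\end{theorem}
\begin{proof}
Scale so that $\Lambda_1(K)=1$. By Lemma \ref{lem:inr}, $r:=r(K)\ge1$. Put $\theta=r^{-1/4}$ and $t=\theta^{-2}/2$, and choose a log-concave $X\in K$ with $\|S\|_1\le1+\theta$. Apply Lemma \ref{lem:smooth} with $F=\R^d$. Part (i) gives $\|S_t\|_p\le1+C\theta$. Part (ii) gives $\E\dist(X_t,K)\le t$, so that
\[
\PP(X_t\notin K+\theta rB)\le t/(\theta r)=\theta/2 .
\]
We use Lemma \ref{lem:cut} with $A=K+\theta rB$, $\tau=\theta r=\theta^{-3}$ and $s=0$. Since $K+2\theta rB\prec(1+2\theta)K$,
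\[
\frac{1-\theta/2}{1+2\theta}\,\Lambda_p(K)\le1+C\theta+p\theta^3 .
\]
This proves \eqref{lin}. As $\Lambda_2\le C\Lambda_1$, it also proves the implication from right to left.

For the converse, scale so that $\Lambda_q(K_n)=1$, and suppose that $\Lambda_p(K_n)\to1$. Let $S_n$ be a score attaining \eqref{score} for the exponent $q$. Then $\|S_n\|_q=1$ and $\|S_n\|_p\to1$. By strict convexity of $\tau\mapsto\tau^{q/p}$, we get $|S_n|\to1$ in probability. The $L^q$ bound upgrades this to convergence in $L^1$. Hence $\E(|S_n|-2)_+\to0$, and Lemma \ref{lem:inr} gives $r(K_n)\to\infty$. By \eqref{lin}, $\Lambda_2(K_n)$ stays bounded away from zero, which completes the proof.
\end{proof}

\section{Reduction to bounded dimension}\label{sec:red}
In this section $K\subset\R^d$ is scaled so that
\begin{equation}\label{norm}
1\le\Lambda_2(K)\le2 .
\end{equation}
Together with Lemma \ref{lem:inr} and Theorem \ref{thm:lin}, this gives
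\begin{equation}\label{norm2}
\lambda(2,K)\le1,\qquad B\prec2K,\qquad C_0^{-1}\le\Lambda_p(K)\le C_0,
\end{equation}
with $C_0$ depending only on $p$. Throughout, $\delta>0$ is smaller than a threshold depending only on $p$.

We call a subspace $E$ \emph{$R$-admissible} if $RB_{E^\perp}\prec K$. Every subspace containing an $R$-admissible one is $R$-admissible. The first lemma produces admissible subspaces of bounded dimension, in a form suited to computation.

\begin{lemma}\label{lem:thin}
Let $R\ge1$, $t=32R^2$ and $f(x)=\PP(x+\sqrt t\,G\in K)$, where $G$ is standard Gaussian in $\R^d$. Then $\max_Kf\ge e^{-t/2}$.

Suppose that $f(x)\ge e^{-t}$. Let $\Sigma$ be the covariance of $x+\sqrt t\,G$ conditioned to lie in $K$, and let $\widehat\Sigma$ be symmetric with $\frac12\Sigma\le\widehat\Sigma\le2\Sigma$. Then the span $E$ of the eigenvectors of $\widehat\Sigma$ with eigenvalues below $t/4$ is $R$-admissible, and $\dim E\le352R^2$.
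\end{lemma}
\begin{proof}
Let $v$ be the first Laplace eigenfunction of $K$, with $\|v\|_2=1$, extended by zero. Jensen's inequality in Fourier space and the bound $2v(x)v(y)\le v(x)^2+v(y)^2$ on $K\times K$ give
\[
e^{-t/2}\le e^{-t\|\nabla v\|_2^2/2}\le\langle v,e^{t\Delta/2}v\rangle\le\int_Kv^2f\le\max_Kf .
\]

The relative entropy of the conditioned law with respect to the law of $x+\sqrt t\,G$ is $-\log f(x)\le t$. Gaussians maximize entropy for a given covariance, so the eigenvalues $\varsigma_i$ of $\Sigma/t$ satisfy
\[
\tfrac12\sum_i(\varsigma_i-1-\log\varsigma_i)\le t .
\]
Each $\varsigma_i\le1/2$ contributes more than $1/11$ to the left side. By the min-max principle, $\dim E\le11t=352R^2$.

A centered log-concave real variable of variance $1$ has density at most $1$ \cite[Lemma 5.5]{LV07}. Its essential supremum is therefore at least $1/2$. Let $\bar x$ be the mean of the conditioned law. Since $\Sigma\ge\frac t8P_{E^\perp}$, every $a\in\R^d$ satisfies
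\[
\max_{y\in K}a\cdot(y-\bar x)\ge\tfrac12(a\cdot\Sigma a)^{1/2}\ge R\,|P_{E^\perp}a| .
\]
This says that $\bar x+RB_{E^\perp}\subset K$.
\end{proof}

In the thin directions we use a finite set of finite element functions. Let $\D(k,n)$ consist of the nonzero continuous functions on $\R^k$ that are piecewise affine on the Kuhn triangulation of the grid $n^{-1}\mathbb Z^k$, vanish outside $[-n,n]^k$, and have nodal values in $n^{-2}\mathbb Z\cap[0,n]$. Any fixed orthonormal basis of a subspace $E$ turns $\D(\dim E,n)$ into a set $\D(E,n)$ of functions on $E$. The convex hull of the support of $u$ is a polytope, denoted by $L_u$.

\begin{lemma}\label{lem:fe}
Given $k$, $\rho\ge1$, $M\ge1$ and $\delta\le1/(2M)$, one can compute $n$ with the following property. Let $\dim E\le k$, let $0\le v\in W^{1,p}(E)\setminus\{0\}$ vanish outside a compact convex set $A\subset\rho B_E$, and let $\Phi(v,s)\le M$. Then some $u\in\D(E,n)$ satisfies
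\[
L_u\subset A+2\delta B_E,\qquad\Phi(u,s)\le\Phi(v,s)+(2M^2+1)\delta .
\]
\end{lemma}
\begin{proof}
Take $\|v\|_p=1$, so that $s\le M$ and $\|\nabla v\|_p\le M$. Let $w$ be the mollification of $v$ with radius $\delta$. The numerator of $\Phi$ does not increase under mollification, and $\|w\|_p\ge1-M\delta\ge1/2$. Hence $\Phi(w,s)\le\Phi(v,s)+2M^2\delta$.

By H\"older's inequality, the $C^2$ norm of $w$ has an explicit bound in terms of $k$ and $\delta$. Let $u$ be the nodal interpolant of $w$, with values rounded down to $n^{-2}\mathbb Z$. Then $\|u-w\|_{W^{1,\infty}}\le C(k,\delta)/n$, and the support of $u$ lies within $\sqrt k/n$ of that of $w$. All claims follow once $n$ is large in terms of $k,\rho,M,\delta$.
\end{proof}

Every product contained in $K$ gives an upper bound for the eigenvalue.

\begin{lemma}\label{lem:up}
Let $E$ be $\delta^{-5}$-admissible. Let $L\subset E$ and $A\subset E^\perp$ be convex bodies with $L+A\prec aK$. If $u\in W^{1,p}(E)\setminus\{0\}$ vanishes outside $L$, then
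\[
\Lambda_p(K)\le(a+\delta)\big[(1+C\delta)\,\Phi(u,\Lambda_2(A))+C\delta\big].
\]
\end{lemma}
\begin{proof}
Put $m=\max\{p,2\}$, $s=\Lambda_2(A)$ and $A'=A+\delta^{-4}B_{E^\perp}$. By \eqref{add}, $L+A'\prec(a+\delta)K$. Since $r(A')\ge\delta^{-4}$ and $\Lambda_1(A')\le s$, Theorem \ref{thm:lin} gives
\[
\Lambda_m(A')\le s+C\delta s^{3/4}\le(1+C\delta)s+C\delta .
\]
Let $Z$ have density proportional to $|u|^p$, and let $Y\in A'$ be independent of $Z$. The score of $(Z,Y)$ is $(S_Z,S_Y)$. For each constant $\alpha$, the triangle inequality in $L^{m/2}$ gives
\[
\E(\alpha^2+|S_Y|^2)^{p/2}\le\big\|\alpha^2+|S_Y|^2\big\|_{m/2}^{p/2}\le(\alpha^2+\|S_Y\|_m^2)^{p/2}.
\]
Conditioning on $Z$ and taking the infimum over $Y$, we get $\Lambda_p(L+A')\le\Phi(u,\Lambda_m(A'))$. The claim follows.
\end{proof}

The main task is to show that some product is nearly optimal. This is not evident, since the sections of $K$ parallel to $E$ vary from point to point. We first separate $E$ from a subspace in which $K$ is extremely wide, and ignore the remaining directions.

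\begin{proposition}\label{prop:dec}
Given $k$ and $\delta$, one can compute $n(k,\delta)$ and $R(k,\delta)\ge\delta^{-5}$ with the following property. Let $K$ satisfy \eqref{norm}, and let $E$ and $F$ be orthogonal subspaces with $\dim E\le k$ and $R(k,\delta)B_F\prec K$. Then there are $u\in\D(E,n(k,\delta))$ and a convex body $A\subset F$ such that
\[
L_u+A\prec(1+8\delta)K,\qquad\Phi(u,\Lambda_2(A))\le\Lambda_p(K)+C\delta .
\]
\end{proposition}
\begin{proof}
Write $\Lambda=\Lambda_p(K)$. Put $\rho=p2^{k+1}/\delta$, and take $n$ from Lemma \ref{lem:fe} with $M=C_0+1$. Then set
\[
N=\#\D(k,n),\qquad t=4N\delta^{-3},\qquad R=t\,\delta^{-2p-3}.
\]
We argue in four steps.

\medskip\noindent\textbf{Step 1. Localization.}
Choose a log-concave $v\in W_0^{1,p}(\Omega)$ with $\Phi(v,0)\le\Lambda+\delta$. On $E$ let $\chi(z)=(1-|z|/\rho)_+$. Since $\chi\ge1/2$ on $\frac\rho2B_E$, we have $p\|\nabla\chi\|_p\le\delta\|\chi\|_p$. For $w\in F^\perp$ define a log-concave function on $E\oplus F$ by
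\[
v^w(z,y)=\chi(z)\,v(w+z+y).
\]
Fubini's theorem and the triangle inequality give
\[
\int\|v^w\|_p^p\,\mathrm dw=\|\chi\|_p^p\|v\|_p^p,\qquad
\Big(\int\|\nabla v^w\|_p^p\,\mathrm dw\Big)^{1/p}\le\|\chi\|_p\|\nabla v\|_p+\|\nabla\chi\|_p\|v\|_p .
\]
So $v^w\ne0$ and $\Phi(v^w,0)\le\Lambda+2\delta$ for some $w$. Translate $K$ so that $w=0$. We obtain a log-concave random vector $X=(Z,Y)$ in $E\oplus F$ with
\[
X\in K,\qquad|Z|\le\rho,\qquad\|S\|_p\le\Lambda+2\delta .
\]

\medskip\noindent\textbf{Step 2. Smoothing along $F$.}
Let $X_t=(Z,Y_t)$ be as in Lemma \ref{lem:smooth}, and put $s=\E|P_FS_t|$. Let $v_y^p$ be the conditional density of $Z$ given $Y_t=y$. The score of this conditional law is $P_ES_t$. By Lemma \ref{lem:smooth}(i),
\begin{equation}\label{fib}
\big\|\Phi(v_{Y_t},s)\big\|_p=\big\|(|P_ES_t|^2+s^2)^{1/2}\big\|_p\le\|S_t\|_p+Ct^{-1/2}\le\Lambda+C\delta .
\end{equation}

Since $RB_F\prec K$, some interior point $x_0$ of $K$ satisfies $x_0+\frac R2B_F\subset K$. Let $g$ be the gauge of $K-x_0$, and put $\phi(x)=(g(x-x_0)-1)_+$. Then $\phi$ is Lipschitz, vanishes on $K$, and has Lipschitz constant at most $2/R$ along $F$. The set $K_1=\{\phi\le\delta\}$ is a translate of $(1+\delta)K$. Lemma \ref{lem:smooth}(ii) and Markov's inequality give
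\begin{equation}\label{out}
\PP(X_t\notin K_1)\le\frac{t\|S\|_1}{\delta R}\le C\delta^{2p+2}\le\tfrac14\delta^{2p+1}.
\end{equation}

\medskip\noindent\textbf{Step 3. One function that fits in many sections.}
For $y\in F$ let $A_y=\{z\in\rho B_E:z+y\in K_1\}$. Call $y$ \emph{good} if
\[
\Phi(v_y,s)\le(1+\delta)\big\|\Phi(v_{Y_t},s)\big\|_p\qquad\text{and}\qquad\int_{E\setminus A_y}v_y^p\le\delta^{2p}.
\]
By Markov's inequality, $Y_t$ satisfies the first condition with probability at least $\delta/2$. By \eqref{out}, it violates the second with probability at most $\delta/4$. Thus $Y_t$ is good with probability at least $\delta/4$.

For a good $y$, apply Lemma \ref{lem:cut} to $v_y$ with $A=A_y$, $\beta=\delta^{2p}$ and $\tau=\delta$. By \eqref{fib}, the resulting function has $\Phi(\cdot,s)\le\Lambda+C\delta\le M$. Lemma \ref{lem:fe} now gives $u\in\D(E,n)$ with $L_u\subset A_y+3\delta B_E$ and
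\begin{equation}\label{goodu}
\Phi(u,s)\le\Lambda+C\delta .
\end{equation}
Hence every good $y$ lies in one of the compact convex sets
\[
Q_u=\{y\in F:\ L_u+y\subset K_1+3\delta B\}
\]
with $u$ satisfying \eqref{goodu}. There are at most $N$ such sets. Fix one for which
\begin{equation}\label{mass}
\PP(Y_t\in Q_u)\ge\delta/(4N)=1/(\delta^2t).
\end{equation}

\medskip\noindent\textbf{Step 4. The linear factor.}
Let $A=Q_u+\sqrt t\,B_F$ and $\psi=(1-\dist(\cdot,Q_u)/\sqrt t)_+$. Let $\nu$ be the density of $Y_t$. Its score is $b=\E[P_FS_t\,|\,Y_t]$, so Lemma \ref{lem:smooth}(i) gives $\|(|b|-s)_+\|_2\le Ct^{-1/2}$. In particular $\sqrt\nu\in W^{1,2}(F)$. The function $\psi\sqrt\nu$ vanishes outside $A$, and
\[
2\|\nabla(\psi\sqrt\nu)\|_2\le\|\psi(Y_t)\,b\|_2+2t^{-1/2}\le s\|\psi\sqrt\nu\|_2+Ct^{-1/2}.
\]
By \eqref{mass}, $\|\psi\sqrt\nu\|_2\ge\delta^{-1}t^{-1/2}$. Therefore $\Lambda_2(A)\le s+C\delta$, and \eqref{goodu} gives the required bound on $\Phi(u,\Lambda_2(A))$. Finally, \eqref{add}, \eqref{norm2} and $\sqrt t\le\delta R$ give
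\[
L_u+A\subset K_1+3\delta B+\sqrt t\,B_F\prec(1+\delta+6\delta+\delta)K .\qedhere
\]
\end{proof}

We cannot simply take $F=E^\perp$, because the width required of $F$ grows with $\dim E$. We therefore use many scales and select one at which the intermediate directions cost almost nothing. Put $J=\lceil\delta^{-4}\rceil$ and $R_1=\delta^{-5}$, and define recursively
\[
k_j=\Big\lceil352\sum_{i\le j}R_i^2\Big\rceil,\qquad n_j=n(k_j,\delta),\qquad R_{j+1}=R(k_j,\delta).
\]
These numbers depend only on $p$ and $\delta$. Taking sums of the subspaces from Lemma \ref{lem:thin}, we obtain a chain
\begin{equation}\label{chain}
E_1\subset\dots\subset E_{J+1},\qquad E_j\ \text{is $R_j$-admissible},\qquad\dim E_j\le k_j .
\end{equation}

\begin{theorem}\label{thm:struct}
Let $K$ satisfy \eqref{norm}. For every chain \eqref{chain} there are $j\le J$, $u\in\D(E_j,n_j)$ and a convex body $A\subset E_j^\perp$ such that
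\[
L_u+A\prec(1+9\delta)K,\qquad\Phi(u,\Lambda_2(A))\le\Lambda_p(K)+C\delta .
\]
\end{theorem}
\begin{proof}
Let $v$ be the first Laplace eigenfunction of $K$ with $\|v\|_2=1$, so that $\|\nabla v\|_2\le1$. The spaces $W_j=E_{j+1}\cap E_j^\perp$ are mutually orthogonal. Hence $\|P_{W_j}\nabla v\|_2^2\le1/J\le\delta^4$ for some $j\le J$. By Fubini's theorem, the restriction of $v$ to some section parallel to $W_j$ has Rayleigh quotient at most $\delta^4$. So there is a convex body $A_0\subset W_j$ with $A_0\prec K$ and $\Lambda_2(A_0)\le2\delta^2$.

Proposition \ref{prop:dec}, with $E=E_j$ and $F=E_{j+1}^\perp$, gives a function $u$ and a convex body $A_1\subset F$. The set $A=\delta A_0+A_1$ is a convex body of $W_j\oplus F=E_j^\perp$. By \eqref{add}, $L_u+A\prec(1+9\delta)K$. Laplace eigenvalues add on orthogonal products, so
\[
\Lambda_2(A)\le\Lambda_2(A_1)+\Lambda_2(\delta A_0)\le\Lambda_2(A_1)+2\delta .
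\]
Since $\Phi(u,\cdot)$ is $1$-Lipschitz, the theorem follows.
\end{proof}

\begin{corollary}\label{cor:prod}
For $1\le p<\infty$ and $\eps>0$ there is $k(p,\eps)$ with the following property. For every convex body $K$, of any dimension, there are a subspace $E$ with $\dim E\le k(p,\eps)$ and convex bodies $L\subset E$, $A\subset E^\perp$ such that $L+A\prec K$ and \eqref{reduced} differs from $\Lambda_p(K)^p$ by at most $\eps\Lambda_p(K)^p$.
\end{corollary}
\begin{proof}
Scale $K$ so that \eqref{norm} holds, and shrink the two bodies of Theorem \ref{thm:struct} by the factor $1+9\delta$. Then $\inf_u\Phi(u,\Lambda_2(A))\le\Lambda_p(K)+C\delta$. Lemma \ref{lem:up} with $a=1$ bounds this infimum from below by $\Lambda_p(K)-C\delta$. In view of \eqref{norm2}, it suffices to take $\delta$ small.
\end{proof}

\section{Randomized algorithm}\label{sec:alg}
The input is a membership oracle for $K$ and a number $D\ge2$ with $B\subset K\subset DB$. We use the real-number model. Oracle calls, random numbers, arithmetic and elementary functions have unit cost, and linear algebra is exact at polynomial cost.

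We need three known algorithms. For the first two, let $Q\subset\R^N$ be a convex body given by a membership oracle, with known balls $x_0+r_0B\subset Q\subset x_0+R_0B$. Let $q$ be a given convex quadratic function with $0\le q\le M$ on $Q$ and $q(x_0)\le1$. The following can be done at a cost polynomial in $N$, $\log(R_0/r_0)$, $\log(2+M)$ and $1/\eta$ \cite{LV06,LV07}.
\begin{itemize}
\item[(T1)] Sample within total variation distance $\eta$ of the density proportional to $e^{-q}$ on $Q$.
\item[(T2)] Estimate $\int_Qe^{-q}$ within a factor $2$, with probability at least $1-\eta$.
\end{itemize}
The third is the ellipsoid method \cite[Section 4.3]{GLS}.
\begin{itemize}
\item[(T3)] A convex $\ell$-Lipschitz function that can be evaluated to any accuracy can be minimized over a ball of radius $R_0$ in $\R^N$ up to an error $\eta$. The number of operations and evaluations, and the number of digits required, are polynomial in $N$ and $\log(\ell R_0/\eta)$.
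\end{itemize}

For a convex body $Q\subset\R^d$ and a subspace $F$, let
\[
\sigma(Q,F):=\inf\{\Lambda_2(A):\ A\ \text{a convex body of }F,\ A\prec Q\}.
\]
This is the normalized Laplace eigenvalue of the best section of $Q$ parallel to $F$. Proposition \ref{prop:linear} computes it in polynomial time. We also write $K\ominus L=\{x:x+L\subset K\}$.

\begin{algorithm}[ht]
\caption{First eigenvalue of the $p$-Laplacian on a convex body}\label{alg}
\begin{algorithmic}[1]
\State (NORMALIZE) Estimate $\Lambda_2(K)=\sigma(K,\R^d)$ and rescale $K$ so that \eqref{norm} holds.
\State (DETECT) Compute a chain \eqref{chain}.
\State (FIT) For each $j\le J$ and $u\in\D(E_j,n_j)$, find a point $x$ that minimizes, up to $\delta$, the least $a$ with $x+L_u\subset aK$. Keep the pair $(j,u)$ if $x+L_u\subset(1+10\delta)K$.
\State (SOLVE) For each pair kept, compute an approximation $\hat s_{j,u}$, with relative error $\delta$, of
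\[
s_{j,u}:=\sigma\big((1+11\delta)K\ominus L_u,\ E_j^\perp\big).
\]
\State (RETURN) Compute $\widehat\Lambda=\min\Phi(u,\hat s_{j,u})$ with relative error $\delta$. Undo the scaling and return $\hat\lambda=(\widehat\Lambda/p)^p$.
\end{algorithmic}
\end{algorithm}

After the NORMALIZE module, $r_0B\subset K\subset Dr_0B$ with a known $r_0$. From \eqref{norm}, \eqref{norm2} and $\Lambda_2(B)\le Cd$ we get $1/(2D)\le r_0\le Cd$.

\begin{lemma}\label{lem:detect}
Let $K$ satisfy \eqref{norm} and let $R\ge1$. With probability at least $1-\eta$, an $R$-admissible subspace of dimension at most $352R^2$ can be computed at a cost polynomial in $d$, $\log D$ and $1/\eta$.
\end{lemma}
\begin{proof}
Let $t$ and $f$ be as in Lemma \ref{lem:thin}, and put $m=\lceil3d/\eta\rceil$. Sample $(x,y_1,\dots,y_m)\in K^{m+1}$ with density proportional to $\exp(-\sum_i|x-y_i|^2/(2t))$. Then $x$ has a log-concave density proportional to $f^m$ on $K$. A log-concave probability density $g$ on $\R^d$ satisfies $\int g\log(\|g\|_\infty/g)\le d$ \cite{BM}. Hence $\E\log(\max_Kf/f(x))\le d/m$. With probability at least $1-\eta/3$, we therefore have
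\[
f(x)\ge e^{-1}\max_Kf\ge e^{-t}.
\]

Next, draw independent samples from the density proportional to $\exp(-|y-x|^2/(2t))$ on $K$, and let $\widehat\Sigma$ be their empirical covariance. As the center in (T1) one may use $(1-\theta)x$ with $\theta=1/(2Dr_0)$. Fourth moments of centered log-concave variables are bounded by an absolute multiple of the squared variance. So Chebyshev's inequality, applied to the entries of $\Sigma^{-1/2}\widehat\Sigma\Sigma^{-1/2}$, shows that $O(d^2/\eta)$ samples give $\frac12\Sigma\le\widehat\Sigma\le2\Sigma$ with probability at least $1-\eta/3$.

All samples are produced by (T1), with total variation errors summing to at most $\eta/3$. Lemma \ref{lem:thin} then gives the subspace.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ with the following property. Let $1\le p<\infty$ and $0<\eps<1$, and run Algorithm \ref{alg} with $\delta=\eps/C_1$, where $C_1=C_1(p)$ is large enough. For every $d$ and every convex body $K$ with $B\subset K\subset DB\subset\R^d$, the output satisfies
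\[
\PP\big(|\hat\lambda-\lambda(p,K)|\le\eps\,\lambda(p,K)\big)\ge\tfrac34 .
\]
The cost is at most $\Gamma_p(\eps)(d\log D)^c$, where $\Gamma_p(\eps)$ depends only on $p$ and $\eps$.
\end{theorem}
\begin{proof}
\textbf{Step 1. Cost.}
The number of pairs $(j,u)$, and the number and size of the vertices of each $L_u$, are bounded in terms of $p$ and $\delta$. We can therefore choose $\eta=\eta(p,\delta)$ so that all calls of Lemma \ref{lem:detect} and Proposition \ref{prop:linear} succeed with probability at least $3/4$. We work on this event. Otherwise the run is stopped when it exceeds its time bound. The first two modules are covered by these two results.

The FIT module minimizes $x\mapsto\max_zg(x+z)$, where $z$ runs through the vertices of $L_u$ and $g$ is the gauge of $K$. This function is convex and $1/r_0$-Lipschitz, and it can be evaluated by bisection. All points where it is at most $2$ satisfy $|x|\le2Dr_0+n_j\sqrt{k_j}$, so it is enough to apply (T3) on this ball.

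For a pair that is kept, the body $Q=(1+11\delta)K\ominus L_u$ satisfies
\[
x+\delta r_0B\subset Q\subset x+4Dr_0B .
\]
Membership in $Q$ takes one oracle call for each vertex of $L_u$. Thus Proposition \ref{prop:linear} applies in the SOLVE module.

To evaluate $\Phi(u,s)$, keep the piecewise constant gradient and replace $u$ itself by a piecewise constant function on a refined mesh, with relative $L^p$ error $\delta/4$. This changes $\Phi(u,s)$ by a relative error at most $\delta$, uniformly in $s$. The cost depends only on $p$ and $\delta$.

All the subroutines have polynomial cost with absolute exponents. This proves the cost bound.

\medskip\noindent\textbf{Step 2. The output is not too small.}
Let $(j,u)$ be kept. Every convex body $A\subset E_j^\perp$ with $A\prec Q$ satisfies $L_u+A\prec(1+11\delta)K$. Since $R_j\ge\delta^{-5}$, Lemma \ref{lem:up} applies. Taking the infimum over $A$ gives
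\[
\Lambda_p(K)\le(1+C\delta)\,\Phi(u,s_{j,u})+C\delta .
\]
Replacing $s_{j,u}$ by $\hat s_{j,u}$ changes $\Phi$ by a factor in $[1-\delta,1+\delta]$. Hence $\widehat\Lambda\ge\Lambda_p(K)-C\delta$.

\medskip\noindent\textbf{Step 3. The output is not too large.}
Let $j$, $u$ and $A$ be given by Theorem \ref{thm:struct}. Since $L_u\prec(1+9\delta)K$, the pair $(j,u)$ is kept. Moreover $A\prec Q$, so $s_{j,u}\le\Lambda_2(A)$. Hence $\widehat\Lambda\le\Lambda_p(K)+C\delta$.

By \eqref{norm2}, both $\widehat\Lambda$ and $\hat\lambda$ have relative error at most $C\delta$, which is at most $\eps$ for large $C_1$.
\end{proof}

\begin{remark}
Taking the median of $O(\log(1/\eta))$ independent runs reduces the failure probability to $\eta$. The recursion for $k_j$ makes $\Gamma_p(\eps)$ a tower of exponentials of height $O(\eps^{-4})$. If $r(K)\Lambda_2(K)\ge C\eps^{-4}$, however, Theorem \ref{thm:lin} shows that one call of the linear solver is enough. The cost is then polynomial in $1/\eps$ as well.
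\end{remark}

\section{Lower bounds}\label{sec:low}
Two standard arguments show that neither randomization nor convexity can be dropped from Theorem \ref{thm:main}. The first is Elekes' argument for the volume \cite{El}.

\begin{proposition}
Let $1\le p<\infty$, and consider algorithms that compute $\Lambda_p(K)$ with relative error less than $1/5$ from a membership oracle.
\begin{itemize}
\item[(i)] A deterministic algorithm that works for all convex bodies $B\subset K\subset\sqrt d\,B$ needs at least $(4/3)^d-2d$ oracle calls.
\item[(ii)] A randomized algorithm that works with probability $3/4$ for all star-shaped domains $B\subset K\subset5B$ needs at least $2^{d/2-1}$ oracle calls.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Run the algorithm on $K=\sqrt d\,B$. Let $K'$ be the convex hull of the points $\pm\sqrt d\,e_i$ and of the queried points that lie in $K$. Then $B\subset K'\subset K$, and the algorithm gives the same output on $K'$. If $K'$ is the hull of $N$ points, then $|K'|\le N2^{-d}|K|$ \cite{El}. The Faber--Krahn inequality gives $\Lambda_p(K')\ge2N^{-1/d}\Lambda_p(K)$. For $N\le(4/3)^d$ the ratio is at least $3/2$, so the output cannot be accurate for both bodies.

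(ii) For a uniformly random unit vector $\omega$, let $K_\omega=B\cup\operatorname{conv}(\{0\}\cup(3\omega+2B))$. Then $\Lambda_p(K_\omega)\le\Lambda_p(B)/2$. The set $K_\omega\setminus B$ lies in the cone of half-angle $\pi/4$ about $\omega$, which contains a given nonzero point with probability at most $2^{-d/2}$. With $N$ oracle calls, the runs on $B$ and on $K_\omega$ therefore differ with probability at most $N2^{-d/2}$. Correctness requires this probability to be at least $1/2$.
\end{proof}

\section{Conclusion}\label{sec:con}
On a convex domain, the nonlinearity of the $p$-Laplacian affects the first eigenvalue, up to any fixed relative error, only through boundedly many directions. These directions can be found by sampling. This gives an approximation scheme for the first eigenvalue and for the Cheeger constant whose cost is polynomial in the dimension. We do not know whether the cost can also be made polynomial in $1/\eps$ for $p\ne2$, or bounded uniformly as $p\to\infty$. The method does not give an approximation of the eigenfunction in norm.

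\appendix
\section{The linear solver}
Here we compute $\sigma(Q,F)$. The method combines the time-discrete Feynman--Kac formula with log-concave integration, and we claim no novelty for that idea. We give the proof because we need the minimum over sections.

For a convex body $A$ of positive dimension and $h>0$, let $T_A=1_Ae^{h\Delta}1_A$ on $L^2(A)$. This operator is compact and positive semidefinite, and it has a positive kernel. Its norm is thus an eigenvalue with a nonnegative eigenfunction.

\begin{lemma}\label{lem:disc}
Let $a=-\log\|T_A\|$. Then $a\le h\lambda(2,A)$. If $a$ is smaller than an absolute constant, then also $h\lambda(2,A)\le(1+Ca^{1/4})a$, with $C$ absolute.
\end{lemma}
\begin{proof}
The first bound follows by testing $T_A$ with the first Laplace eigenfunction and using Jensen's inequality in Fourier space.

For the second, let $T_Af=e^{-a}f$ with $\|f\|_2=1$, and put $v=e^{h\Delta/2}f$. Then $\|v\|_2^2=e^{-a}$. For $\tau\ge0$, both $\tau e^{-\tau}$ and $(1-e^{-\tau/2})^2$ are at most $1-e^{-\tau}$. With $\beta=e^a-1$, Plancherel's theorem therefore gives
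\[
h\|\nabla v\|_2^2\le\beta\|v\|_2^2,\qquad\int_{A^c}v^2\le\|v-f\|_2^2\le\beta\|v\|_2^2 .
\]
Apply Lemma \ref{lem:cut} with $p=2$, $s=0$ and $\tau=\theta\,r(A)$, where $\theta=\beta^{1/4}$. Since $1/r(A)\le\Lambda_2(A)$,
\[
\frac{1-\beta}{1+\theta}\,\Lambda_2(A)\le2\sqrt{\beta/h}+2\theta\Lambda_2(A).
\]
For small $a$ we absorb the last term and square.
\end{proof}

\begin{proposition}\label{prop:linear}
Let $Q\subset\R^d$ be a convex body given by a membership oracle, with known balls $x_0+r_0B\subset Q\subset x_0+R_0B$, and let $F$ be a subspace. With probability at least $1-\eta$, one can compute $\sigma(Q,F)$ with relative error $\delta$ at a cost polynomial in $d$, $\log(R_0/r_0)$, $1/\delta$ and $1/\eta$.
\end{proposition}
\begin{proof}
We may assume that $x_0=0$, $r_0=1$, $R_0\ge2$, $l:=\dim F\ge1$, and that $\delta$ is small. Put $\lambda_*=\sigma(Q,F)^2/4$, so that $1/(4R_0^2)\le\lambda_*\le Cd^2$. For $w\in W:=P_{F^\perp}Q$, let $Q_w=\{y\in F:w+y\in Q\}$. Let $a=a(h)$ be the infimum of $-\log\|T_{Q_w}\|$ over the sections with nonempty interior in $F$. By Lemma \ref{lem:disc},
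\begin{equation}\label{ah}
a\le h\lambda_*,\qquad\text{and}\qquad h\lambda_*\le(1+Ca^{1/4})a\quad\text{if $a$ is small}.
\end{equation}

\medskip\noindent\textbf{Step 1. Computing $a(h)$.}
Let $I_m=\int_Wz(w)\,\mathrm dw$, where
\[
z(w)=\langle1,T_{Q_w}^m1\rangle=(4\pi h)^{-lm/2}\int_{Q_w^{m+1}}\exp\Big(-\sum_{i=1}^m\frac{|y_i-y_{i-1}|^2}{4h}\Big)\mathrm dy_0\cdots\mathrm dy_m .
\]
Clearly $I_m\le|Q|e^{-ma}$.

For a lower bound, fix a section $Q_{w_*}$ with nonempty interior. Let $\mu$ be the norm of its operator and $f\ge0$ the normalized eigenfunction. The heat kernel is at most $(4\pi h)^{-l/2}$, so $\mu\le(4\pi h)^{-l/2}\langle1,f\rangle^2$. Hence
\[
z(w_*)\ge\mu^m\langle1,f\rangle^2\ge\mu^{m+1}(4\pi h)^{l/2}.
\]
Let $\theta=1/(2d(m+1))$. For $w\in(1-\theta)w_*+\theta W$, convexity gives $(1-\theta)Q_{w_*}\prec Q_w$. A change of variables then yields $z(w)\ge(1-\theta)^{l(m+1)}z(w_*)\ge z(w_*)/2$. Taking the supremum over $w_*$, we obtain
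\[
I_m\ge\tfrac12\theta^{d-l}|W|(4\pi h)^{l/2}e^{-(m+1)a}.
\]
Since $B_{F^\perp}\subset W$ and $Q\subset R_0B$, the two bounds give
\[
\Big|a+\frac1m\log I_m\Big|\le\frac{a+Cd\log(dmR_0)+d\,|\log h|}{m}.
\]

Up to a known factor, $I_m$ is an integral of the form in (T2). Its domain $\{(w,y_0,\dots,y_m):w+y_i\in Q\text{ for all }i\}$ is convex and lies between the balls of radii $1$ and $\sqrt{m+1}\,R_0$ about the origin. With $m$ polynomial in $d$, $\log R_0$, $|\log h|$ and $1/\delta$, we obtain $\hat a(h)$ such that
\begin{equation}\label{ahat}
|\hat a-a|\le\delta^5(1+a).
\end{equation}

\medskip\noindent\textbf{Step 2. Choosing $h$.}
Try $h=R_0^2,\ R_0^2/2,\ R_0^2/4,\dots$, and stop as soon as $\hat a(h)\le\delta^4$. By \eqref{ah} and \eqref{ahat}, this test is passed whenever $h\lambda_*\le\delta^4/2$. So there are $O(\log(dR_0/\delta))$ trials, and we divide the failure probability $\eta$ among them.

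At the final $h$ we have $a\le2\delta^4$. We also have $h\lambda_*\ge\delta^4/4$, because either $h=R_0^2$ or the test failed at $2h$. Now \eqref{ah} and \eqref{ahat} give
\[
|\hat a-h\lambda_*|\le2\delta^5+C\delta a\le C\delta\,h\lambda_* .
\]
Thus $2\sqrt{\hat a/h}$ approximates $\sigma(Q,F)$ with relative error $C\delta$. Replacing $\delta$ by $\delta/C$ completes the proof.
\end{proof}

\end{document}
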